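\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\arccot}{\operatorname{arccot}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CL}{\mathcal{L}}

\begin{document}

\title[Smoothing of viscosity subsolutions]{Smoothing of viscosity subsolutions and the special Lagrangian equation with subcritical phase}
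\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs of Hessian equations such that every viscosity subsolution of the first is, locally on a Riemannian manifold, a decreasing limit of smooth subsolutions of the second. No convexity or uniform ellipticity is assumed. In particular, subsolutions of the special Lagrangian equation can be smoothed if and only if the phase satisfies $|\Theta|\geq (n-2)\pi/2$, and for all other phases we compute exactly how much phase is lost. The proof has two ingredients: a piecewise smooth approximation obtained by Perron's method, and a Morse theoretic obstruction to rounding off corners. The second also shows that, at every subcritical phase, the Dirichlet problem in a ball has no classical solution for an open set of continuous boundary data.
\end{abstract}

\maketitle

\section{Introduction and main result}

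\subsection{Basic notation}

Throughout, $(M,g)$ is a Riemannian manifold without boundary, of dimension $n\geq 2$. We write $\Sym(m)$ for the real symmetric $m\times m$ matrices, regarded also as quadratic forms. The eigenvalues of $A\in\Sym(m)$ are $\lambda_1(A)\leq\dots\leq\lambda_m(A)$, and $A|_V$ is the restriction of the form $A$ to a subspace $V$.

Following F.R. Harvey and H.B. Lawson, \cite{HL1,HL2}, we describe an equation by the set of Hessians allowed to its subsolutions. A {\it Hessian subequation} is a closed set $\emptyset\neq F\subsetneq\Sym(n)$ such that
\begin{equation}\label{eq:mono}
A\in F,\quad \lambda_i(B)\geq\lambda_i(A)\ \text{ for all } i\quad\Longrightarrow\quad B\in F.
\end{equation}
Thus $F+\ve I\subset\Int F$ for $\ve>0$, and $tI\in \Int F$ for large $t$. Since $F$ is $O(n)$-invariant, the condition $\Hess\vp(x)\in F$ makes sense on $M$. An upper semicontinuous function $u$ with values in $[-\infty,+\infty)$ is {\it $F$-subharmonic} if $\Hess \vp(x)\in F$ whenever $\vp$ is $C^2$ and $u-\vp$ has a finite local maximum at $x$. If $u$ is $C^2$, this just means that $\Hess u\in F$ everywhere.

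For $1\leq m\leq n$ we set
\begin{equation}\label{eq:Fm}
F_m=\overline{\{A|_{\rr^m}: A\in F\}}=\overline{\{C\in\Sym(m): C\oplus tI_{n-m}\in F\text{ for some }t\}}.
\end{equation}
The two descriptions agree by \eqref{eq:mono} and the interlacing inequalities
\begin{equation}\label{eq:interlace}
\lambda_i(A)\leq\lambda_i(A|_V)\leq\lambda_{i+n-m}(A),\qquad \dim V=m.
\end{equation}
The set $F_m$ satisfies \eqref{eq:mono}, so it is defined on every $m$-dimensional Euclidean space. It may be the whole of $\Sym(m)$.

Our two model families are
\[
\CP_q=\{A:\lambda_q(A)\geq0\},\qquad
\CL_\Theta=\Big\{A:\sum_{i=1}^n\arctan\lambda_i(A)\geq\Theta\Big\},
\]
where $1\leq q\leq n$ and $|\Theta|<n\pi/2$. The second one corresponds to the special Lagrangian equation. Its phase $\Theta$ is called {\it subcritical} if $|\Theta|<(n-2)\pi/2$.

\subsection{The smoothing problem}

Call a compact set $K\subset M$ {\it small} if some smooth function has positive definite Hessian on $K$. Geodesic balls of small radius are small, and so are all compact subsets of $\rr^n$ or of a Cartan--Hadamard manifold.

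\begin{definition}
A pair $(F,G)$ of Hessian subequations has the Smoothing Property on $M$ if, for every small compact set $K$ and every function $u$ which is $F$-subharmonic near $K$, there are $u_j\in C^\infty(M)$ such that, on $K$,
\begin{enumerate}
\item[a)] $u<u_{j+1}<u_j$;
\item[b)] $u_j\to u$ pointwise;
\item[c)] $\Hess u_j\in\Int G$.
\end{enumerate}
\end{definition}

Smoothing is what allows one to apply differentiation, integration by parts and Morse theory to weak subsolutions. This leads to the following basic question of nonlinear potential theory.

\begin{problem}\label{pb}
For which $F$ does $(F,F)$ have the Smoothing Property? When it does not, by how much must $F$ be enlarged?
\end{problem}

The closest results known to us are these.
\begin{itemize}
\item R. Richberg, \cite{Ri}, smoothed continuous strictly plurisubharmonic functions. R. Greene and H. Wu, \cite{GW}, treated strictly convex and subharmonic functions on Riemannian manifolds.
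\item Harvey, Lawson and S. Pli\'s, \cite{HLP}, extended Richberg's technique to {\it convex} subequations. Their results include all convex subequations with constant coefficients on $\rr^n$.
\item N.V. Krylov, \cite{Kr}, showed that {\it uniformly elliptic} equations, convex or not, can be approximated by equations having $C^{1,1}_{loc}$ solutions.
\item For one non-convex family in complex analysis the answer is known. K. Diederich and J.E. Forn\ae ss, \cite{DF}, proved that $q$-convex functions with corners on a complex $n$-manifold are limits of smooth $\tilde q$-convex functions, where $\tilde q=n-\lfloor n/q\rfloor+1$, and that $\tilde q$ is optimal. L. Bungart, \cite{Bu}, showed that continuous $q$-plurisubharmonic functions are limits of piecewise smooth ones.
\end{itemize}

Convolution needs $F$ to be convex, and approximation by solutions of auxiliary equations needs a regularity theory. Both are missing for $\CL_\Theta$ with subcritical phase. Its boundary is not a convex hypersurface, \cite{Yu}, and the equation has singular solutions, constructed by N. Nadirashvili and S. Vl\u{a}du\c{t}, \cite{NV}, by D. Wang and Y. Yuan, \cite{WY}, and by C. Mooney and O. Savin, \cite{MS}. As far as we know, Problem \ref{pb} was open already in this case.

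\subsection{Main result}

We first approximate a subsolution by a maximum of finitely many smooth functions (Section \ref{sec:piecewise}). Where $k+1$ of them meet, rounding off the corner makes the Hessian very large in $k$ directions and averages $k+1$ Hessians in the other $n-k$ directions (Section \ref{sec:corners}). A balance of this kind also underlies the number $\tilde q$ of \cite{DF}. We then show by Morse theory that no other method of smoothing can do better (Section \ref{sec:morse}). The outcome is a complete solution of Problem \ref{pb}.

\begin{theorem}\label{th:main}
Let $F,G\subset\Sym(n)$ be Hessian subequations and let $(M,g)$ be any Riemannian $n$-manifold. The following are equivalent.
\begin{enumerate}
\item[(i)] For each $1\leq m\leq n$, every convex combination of $n-m+1$ elements of $F_m$ belongs to $G_m$.
\item[(ii)] The pair $(F,G)$ has the Smoothing Property on $M$.
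\item[(iii)] There is a point $o\in M$ such that every Lipschitz $F$-subharmonic function defined near $o$ is, on some neighborhood of $o$, a uniform limit of $G$-subharmonic functions of class $C^2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:noloss}
The pair $(F,F)$ has the Smoothing Property if and only if $F_{n-1}$ is convex.
\end{corollary}

The condition holds if $F$ is convex. It also holds if $n=2$, and if $F$ is uniformly elliptic, since then $F_{n-1}=\Sym(n-1)$. For the model families the optimal loss can be computed (Section \ref{sec:models}).

\begin{theorem}\label{th:models}
{\rm (1)} The pair $(\CP_q,\CP_{q'})$ has the Smoothing Property if and only if $q'\geq n-\lfloor n/q\rfloor+1$.

{\rm (2)} Write $n\pi/2-\Theta=(q-1)\pi+\beta$, with $q$ an integer and $\beta\in(0,\pi]$. The pair $(\CL_\Theta,\CL_{\Theta'})$ has the Smoothing Property if and only if $\Theta'\leq\Theta^*$, where
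\[
\Theta^*=\Big(\Big\lfloor\frac nq\Big\rfloor-\frac n2\Big)\pi-
\begin{cases}
\beta&\text{if $q$ divides $n$},\\
0&\text{otherwise}.
\end{cases}
\]
Moreover, $\Theta^*=\Theta$ if and only if $|\Theta|\geq(n-2)\pi/2$.
\end{theorem}

Part (1) is the real counterpart of the theorem of Diederich and Forn\ae ss. In part (2), $\Theta^*$ is negative as soon as $\Theta<(n-2)\pi/2$. For instance, if $n=3$ then $\Theta^*=-\pi/2$ for all subcritical phases.

The obstruction also applies to solutions.

\begin{theorem}\label{th:dirichlet}
Let $F$ be a Hessian subequation such that $F_{n-1}$ is not convex, and let $B\subset\rr^n$ be the unit ball. There is a non-empty open set $\mathcal U\subset C(\partial B)$ such that, for $\phi\in\mathcal U$, the problem
\[
D^2v\in\partial F\ \text{ in }B,\qquad v=\phi\ \text{ on }\partial B
\]
has no solution in $C^2(B)\cap C(\overline B)$. This applies to the special Lagrangian equation with any subcritical phase, in every dimension $n\geq3$.
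\end{theorem}

A continuous viscosity solution always exists, \cite{HL1}. For $\phi\in\mathcal U$ it is therefore singular, and it stays singular under all uniformly small perturbations of the data. Unlike the examples of \cite{NV,WY,MS}, our argument does not describe the singularities.

The invariance under $O(n)$ and the $C^2$ regularity are both used in Section \ref{sec:morse}. We do not know whether Theorem \ref{th:main} remains true with $C^1$ in place of $C^2$ in (iii).

\section{Piecewise smooth approximation of viscosity subsolutions}\label{sec:piecewise}

Fix a small compact set $K$. A function $w=\max(w_1,\dots,w_N)$, with $w_i\in C^\infty(M)$, is called {\it admissible} if
\[
x\in K,\quad w_i(x)=w(x)\quad\Longrightarrow\quad\Hess w_i(x)\in\Int F.
\]
The maximum of two admissible functions is admissible. We show that there are enough of them, with no assumption on $F$. The idea of producing piecewise smooth approximations by Perron's method goes back to \cite{Bu}. We use the viscosity form of that method, due to H. Ishii, \cite{Is}, and the semijets $J^{2,\pm}$ and their closures $\overline J^{2,\pm}$ as in \cite{CIL}.

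\begin{proposition}\label{prop:piecewise}
Let $u$ be $F$-subharmonic near $K$, and let $\psi$ be continuous near $K$ with $u<\psi$ on $K$. Then $u<w<\psi$ on $K$ for some admissible function $w$.
\end{proposition}

\begin{proof}
Choose a compact neighborhood $L$ of $K$ and $\rho\in C^\infty(M)$ such that $u$ is $F$-subharmonic near $L$ and, on $L$,
\[
u<\psi,\qquad \rho>0,\qquad \Hess\rho\geq g.
\]
Fix $\eta>0$ so small that $\tilde u=u+\eta\rho<\psi$ on $L$.

Let $\CA$ be the family of admissible functions $w$ with $w<\psi$ on $L$. It contains $t\rho-t'$ for suitable large constants $t,t'$. Hence $W=\sup_{w\in\CA}w$ is bounded and lower semicontinuous on $L$. Since $\CA$ is closed under finite maxima, a covering argument gives:
\begin{itemize}
\item[($*$)] if $E\subset L$ is compact, $\vp$ is upper semicontinuous and $\vp<W$ on $E$, then $\vp<w$ on $E$ for some $w\in\CA$.
\end{itemize}
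It is therefore enough to prove that $\tilde u\leq W$ on $K$.

First, $W=\psi$ on $L\setminus K$. Indeed, let $x\in L\setminus K$, $a<\psi(x)$ and $w\in\CA$. Take a cut-off function $0\leq\chi\leq1$ with $\chi(x)=1$, supported in $\{\psi>a\}\setminus K$, and put $\vp=\chi a+(1-\chi)(\min_Lw-1)$. Then $\max(w,\vp)\in\CA$, so $W(x)\geq a$.

Next, fix a chart and a smooth orthonormal frame $e_1,\dots,e_n$ on it. Let $H(x,p,X)\in\Sym(n)$ be the Riemannian Hessian, in this frame, of a function whose first and second coordinate derivatives at $x$ are $p$ and $X$:
\[
H(x,p,X)_{ab}=\big(X_{ij}-\Gamma^l_{ij}(x)p_l\big)\,e_a^i(x)\,e_b^j(x).
\]

\begin{lemma}\label{lem:super}
If $y\in\Int L$, $W(y)<\psi(y)$ and $(p,Y)\in\overline J^{2,-}W(y)$, then $H(y,p,Y)\notin\Int F$.
\end{lemma}

\begin{proof}
The complement of $\Int F$ is closed, and the values of $W$ converge along the sequences that define $\overline J^{2,-}$. So we may assume $(p,Y)\in J^{2,-}W(y)$.

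Suppose that $H(y,p,Y)\in\Int F$. Decreasing $Y$ slightly, we find a quadratic polynomial $\vp$ and a closed coordinate ball $D\subset L$ centered at $y$ such that
\[
\vp(y)=W(y),\qquad \vp<W\text{ on }D\setminus\{y\},\qquad \vp<\psi\text{ and }\Hess\vp\in\Int F\text{ on }D.
\]
Let $D'$ be the concentric open ball of half the radius. For small $a>0$ we have $\vp+a<\psi$ on $D$ and $\vp+a<W$ on $D\setminus D'$. By ($*$), there is $w\in\CA$ with $\vp+a<w$ on $D\setminus D'$.

Take a cut-off function $0\leq\chi\leq 1$, equal to $1$ on $D'$ and supported in $\Int D$, and set
\[
\tilde\vp=\chi\,(\vp+a)+(1-\chi)(\min_Lw-1).
\]
Then $\tilde\vp<w$ on $L\setminus D'$ and $\tilde\vp=\vp+a$ on $D'$. Thus $\max(w,\tilde\vp)\in\CA$. Its value at $y$ exceeds $W(y)$, a contradiction.
\end{proof}

Suppose now that $\tilde u-W$ has a positive maximum on $L$. It is attained at some $x_0\in K$, and $W(x_0)<\psi(x_0)$. In a chart centered at $x_0$, put $\hat u=\tilde u-|x|^4$. Then $\hat u-W$ has a strict local maximum at $0$. Moreover, for $x$ near $0$,
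\begin{equation}\label{eq:strict}
(p,X)\in\overline J^{2,+}\hat u(x)\quad\Longrightarrow\quad H(x,p,X)\in F+\tfrac\eta2 I.
\end{equation}
Let $(x_\ve,y_\ve)$ maximize $\hat u(x)-W(y)-|x-y|^2/(2\ve)$ as $x,y$ vary in a fixed small closed ball around $0$. By \cite[Lemma 3.1]{CIL} and semicontinuity, as $\ve\to0$,
\[
x_\ve,\,y_\ve\to0,\qquad |x_\ve-y_\ve|^2/\ve\to0,\qquad W(y_\ve)\to W(x_0).
\]
Put $p=(x_\ve-y_\ve)/\ve$. The theorem on sums, \cite[Theorem 3.2]{CIL}, provides $(p,X)\in\overline J^{2,+}\hat u(x_\ve)$ and $(p,Y)\in\overline J^{2,-}W(y_\ve)$ with
\[
X(\xi,\xi)-Y(\zeta,\zeta)\leq\frac3\ve\,|\xi-\zeta|^2\qquad\text{for all }\xi,\zeta\in\rr^n.
\]
Apply this to $\xi=\sum c_ae_a(x_\ve)$ and $\zeta=\sum c_ae_a(y_\ve)$. The frame and the Christoffel symbols are Lipschitz, so
\[
H(x_\ve,p,X)-H(y_\ve,p,Y)\leq c\,\frac{|x_\ve-y_\ve|^2}{\ve}\,I,
\]
with $c$ independent of $\ve$. By \eqref{eq:strict}, $H(y_\ve,p,Y)\in\Int F$ for small $\ve$. Since $W(y_\ve)<\psi(y_\ve)$ for small $\ve$, this contradicts Lemma \ref{lem:super}.
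\end{proof}

\section{Rounding off the corners}\label{sec:corners}

Condition (i) of Theorem \ref{th:main} enters only at this stage.

\begin{proposition}\label{prop:corners}
Assume {\rm (i)}. Every admissible function is the uniform limit of functions $v\in C^\infty(M)$ with $\Hess v\in\Int G$ on $K$.
\end{proposition}

\begin{proof}
Let $w=\max(w_1,\dots,w_N)$ be admissible. On the compact set $\{x\in K:\Hess w_i(x)\notin\Int F\}$ the function $w-w_i$ has a positive lower bound. Hence admissibility is preserved when small constants are added to the $w_i$.

By Sard's theorem, for almost every choice of these constants the following holds. Whenever $i_0,\dots,i_k$ are distinct and $w_{i_0}(x)=\dots=w_{i_k}(x)$, the covectors
\begin{equation}\label{eq:indep}
dw_{i_1}-dw_{i_0},\ \dots,\ dw_{i_k}-dw_{i_0}\quad\text{are linearly independent at }x.
\end{equation}
We assume this from now on, and consider the usual regularization
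\[
v_t=\frac1t\log\sum_ie^{tw_i},\qquad w\leq v_t\leq w+\frac{\log N}t.
\]
With the weights $a_i=e^{tw_i}/\sum_je^{tw_j}$, we have $\Hess v_t=B_t+tR_t$, where
\[
B_t=\sum_ia_i\Hess w_i,\qquad R_t=\sum_{i<j}a_ia_j\,(dw_i-dw_j)^{\otimes2}\geq0.
\]
We \emph{claim} that $\Hess v_t\in\Int G$ on $K$ for all large $t$.

If not, there are $t_\nu\to\infty$ and $x_\nu\to x$ in $K$ with $\Hess v_{t_\nu}(x_\nu)\notin\Int G$. We work in an orthonormal frame near $x$. Passing to a subsequence, the weights at $(t_\nu,x_\nu)$ converge to numbers $\bar a_i$. Then $B_{t_\nu}(x_\nu)\to B$ and $R_{t_\nu}(x_\nu)\to R$, where $B$ and $R$ are given by the formulas above at $x$, with weights $\bar a_i$.

Let $J=\{i:\bar a_i>0\}$ have $k+1$ elements. Since $a_i\leq e^{t(w_i-w)}$, we have $w_i(x)=w(x)$ for $i\in J$. By \eqref{eq:indep}, the kernel $V$ of $R$ has dimension $m=n-k$. By admissibility, there is $\ve>0$ such that $\Hess w_i(x)-3\ve I\in F$ for all $i\in J$.

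If $m\geq1$, then $(B-3\ve I)|_V$ is a convex combination of $n-m+1$ elements of $F_m$, so it lies in $G_m$. Hence there is $A\in G$ with
\[
A|_V\leq(B-2\ve I)|_V.
\]
If $m=0$, take any $A\in G$. In both cases $B-A-\ve I$ is positive definite on the kernel of $R\geq0$. Therefore $B+t_*R\geq A+\ve I$ for some $t_*>0$. For large $\nu$ we get
\[
\Hess v_{t_\nu}(x_\nu)\geq B_{t_\nu}(x_\nu)+t_*R_{t_\nu}(x_\nu)\geq A+\tfrac\ve2I\in\Int G.
\]
This contradiction proves the claim.
\end{proof}

\begin{corollary}\label{cor:suff}
In Theorem \ref{th:main}, {\rm (i)} implies {\rm (ii)}, and {\rm (ii)} implies {\rm (iii)}.
\end{corollary}

\begin{proof}
Assume (i). Choose continuous functions $\psi_j$ on $M$ which, on $K$, are larger than $u$ and decrease to $u$. Start from $u_0=\psi_1$. Propositions \ref{prop:piecewise} and \ref{prop:corners} give inductively $u_j\in C^\infty(M)$ with
\[
u<u_j<\min(\psi_j,u_{j-1}),\qquad \Hess u_j\in\Int G\qquad\text{on }K.
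\]
This is (ii). Finally, (iii) follows from (ii) and Dini's theorem on a small closed ball.
\end{proof}

\section{A Morse theoretic obstruction}\label{sec:morse}

Fix $o\in M$ and normal coordinates $x$ centered at $o$, and let $B_r=\{|x|<r\}$. We only consider radii so small that $|x|^2$ has positive definite Hessian on $\overline B_r$. The next result excludes much more than uniform approximation, since the upper bound is imposed only on the boundary.

\begin{proposition}\label{prop:obstruction}
Suppose that {\rm (i)} fails. Then there are finitely many smooth functions $u_i$, with $\Hess u_i\in\Int F$ near $o$, such that $u=\max_iu_i$ has the following property. For every small $r>0$ there is $\ve>0$ such that no $G$-subharmonic function $v\in C^2(B_r)\cap C(\overline B_r)$ satisfies
\begin{equation}\label{eq:sandwich}
v\geq u-\ve\ \text{ in }B_r,\qquad v\leq u+\ve\ \text{ on }\partial B_r.
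\end{equation}
\end{proposition}

We use a linking lemma, whose proof is postponed. It is a form of the argument of A. Andreotti and T. Frankel, \cite{AF}.

\begin{lemma}\label{lem:link}
Let $f\in C^2(B_r)$ satisfy $\lambda_m(\Hess f)>0$ everywhere. Let $Z\subset B_r$ be relatively closed and non-empty. If $\gamma:S^{m-1}\to B_r\setminus Z$ is continuous and non-trivial in the reduced homology group $\tilde H_{m-1}(B_r\setminus Z)$, then
\[
\inf_Zf\leq\max_{S^{m-1}}f\circ\gamma.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
Let (i) fail for some $m$. Put $k=n-m$ and write $x=(x',y)\in\rr^m\times\rr^k$. Since $G_m$ is closed, we can find $A_0,\dots,A_k\in\Int F$, weights $a_i\geq0$ with $\sum a_i=1$, and $\delta>0$ such that
\[
C+3\delta I\notin G_m,\qquad\text{where } C=\sum_ia_iA_i|_{\rr^m}.
\]
Choose affinely independent points $p_0,\dots,p_k\in\rr^k$ with $\sum a_ip_i=0$, and a constant $\Lambda\geq\max_i\|A_i\|+4\delta$. Define
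\[
u_i(x)=p_i\cdot y+\tfrac12A_i(x,x),\qquad
Q(x)=\tfrac12C(x',x')+\delta|x'|^2-\tfrac\Lambda2|y|^2.
\]
The Christoffel symbols vanish at $o$. Hence, near $o$ and in an orthonormal frame that agrees with the coordinate frame at $o$, we have $\Hess u_i\in\Int F$ and
\[
\Hess Q\leq T:=(C+3\delta I_m)\oplus(\delta-\Lambda)I_k.
\]

We \emph{claim} that
\begin{equation}\label{eq:index}
\lambda_m(A-T)>0\qquad\text{for every }A\in G.
\end{equation}
Otherwise $A|_V\leq T|_V$ on some $m$-dimensional subspace $V$, and so $T|_V\in G_m$. By the choice of $\Lambda$, the $m$ largest eigenvalues of $T$ are those of $C+3\delta I$. Then \eqref{eq:interlace} gives $\lambda_i(T|_V)\leq\lambda_i(C+3\delta I)$ for all $i\leq m$. This forces $C+3\delta I\in G_m$, which is false.

Next we compare $u$ with $Q$ on two linked sets. On $Z=\{x'=0\}$,
\begin{equation}\label{eq:Z}
u\geq\sum_ia_iu_i=\tfrac12\sum_ia_iA_i(x,x)\geq Q.
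\end{equation}
On the other hand, the vectors $p_i-p_0$, $1\leq i\leq k$, form a basis of $\rr^k$. By the implicit function theorem, near $o$ the corner $\{u_0=\dots=u_k\}$ is a smooth graph $y=h(x')$, with $h(0)=0$ and $dh(0)=0$. On this graph $u=\sum a_iu_i$, so that
\[
u-Q=-\delta|x'|^2+O(|x'|^3).
\]
For small $r$ and $\omega\in S^{m-1}$, the curve $t\mapsto(t\omega,h(t\omega))$, $t>0$ small, crosses $\partial B_r$ at exactly one point $\gamma_0(\omega)$. The map $\gamma_0$ is continuous, and
\begin{equation}\label{eq:S}
u-Q\leq-\delta r^2/2\qquad\text{on the image of }\gamma_0.
\end{equation}

Set $\ve=\delta r^2/8$. Suppose that $v$ is as in the statement and satisfies \eqref{eq:sandwich}, and let $f=v-Q$. By \eqref{eq:index}, $\lambda_m(\Hess f)>0$ in $B_r$. By \eqref{eq:Z} and \eqref{eq:S},
\[
f\geq-\ve\ \text{ on }Z\cap B_r,\qquad f\circ\gamma_0\leq-3\ve.
\]
For $\tau<1$ close to $1$, the map $\gamma=\tau\gamma_0$ takes values in $B_r\setminus Z$ and satisfies $f\circ\gamma\leq-2\ve$. Its composition with $x\mapsto x'/|x'|$ is the identity of $S^{m-1}$, so it is non-trivial in $\tilde H_{m-1}(B_r\setminus Z)$. This contradicts Lemma \ref{lem:link}.
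\end{proof}

\begin{remark}
For $n=3$ and $F=G=\CL_0$ one can take $A_0=\operatorname{diag}(-6,2,2)$, $A_1=\operatorname{diag}(2,-6,2)$ and equal weights. Indeed, $2\arctan2>\arctan6$, while $C=-2I_2\notin G_2$. This gives the explicit subsolution
\[
u=x_3^2-x_1^2-x_2^2+\big|x_3-2x_1^2+2x_2^2\big|
\]
on $\rr^3$, which is not a uniform limit of $C^2$ subsolutions on any neighborhood of the origin.
\end{remark}

We now supply the missing proof.

\begin{proof}[Proof of Lemma \ref{lem:link}]
Suppose that $\max f\circ\gamma+5\eta<\inf_Zf$ for some $\eta>0$. Choose $s<r$ such that $B_s$ contains the image of $\gamma$. Let $\tilde f$ be smooth on $\overline B_s$, with $|\tilde f-f|<\eta$ and $\lambda_m(\Hess\tilde f)>0$. The function $b=(s^2-|x|^2)^{-1}$ is positive and convex on $B_s$. Consider
\[
f_1=\tilde f+\ell+\kappa b.
\]
Here $\kappa>0$ is so small that $\kappa b\circ\gamma<\eta$, and $\ell$ is a linear function of the coordinates, so small that $|\ell|<\eta$ and $\lambda_m(\Hess(\tilde f+\ell))>0$ on $\overline B_s$. By Sard's theorem, $\ell$ can be chosen so that $f_1$ is a Morse function.

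Then $f_1$ is an exhaustion of $B_s$. It has finitely many critical points, because $|\nabla f_1|\to\infty$ at $\partial B_s$, and all of them have index at most $m-1$. Pick a regular value $c$ of $f_1$ with
\[
\max f\circ\gamma+3\eta<c<\inf_Zf-2\eta.
\]
The set $X=\{f_1\leq c\}$ contains the image of $\gamma$ and does not meet $Z$. By Morse theory, \cite[\S3]{Mi}, up to homotopy $B_s$ is obtained from $X$ by attaching cells of dimension at most $m-1$. Hence $H_m(B_s,X)=0$, and $\tilde H_{m-1}(X)$ injects into $\tilde H_{m-1}(B_s)=0$. So $\gamma$ is homologically trivial in $X\subset B_r\setminus Z$, a contradiction.
\end{proof}

The function $u$ of Proposition \ref{prop:obstruction} is Lipschitz and $F$-subharmonic near the arbitrary point $o$. Hence (iii) implies (i). Together with Corollary \ref{cor:suff}, this proves Theorem \ref{th:main}.

\section{Optimal losses and the Dirichlet problem}\label{sec:models}

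The remaining statements are obtained by making condition (i) explicit.

\begin{proof}[Proof of Corollary \ref{cor:noloss}]
Let $G=F$. Condition (i) is trivial for $m=n$, and for $m=n-1$ it says that $F_{n-1}$ is convex. If $m<n-1$, then $F_m$ is the closure of a linear image of $F_{n-1}$. So it is convex whenever $F_{n-1}$ is.
\end{proof}

For $C\in\Sym(m)$ we put
\[
\sigma(C)=\sum_{i=1}^m\arccot\lambda_i(C)\in(0,m\pi).
\]
Since $\arccot=\pi/2-\arctan$, formula \eqref{eq:Fm} gives, for every $m$,
\begin{equation}\label{eq:Lm}
(\CL_\Theta)_m=\{C\in\Sym(m):\sigma(C)\leq n\pi/2-\Theta\}.
\end{equation}
The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:phase}
Let $m,j,q\geq1$ be integers and let $\beta\in(0,\pi]$. The supremum of $\sigma$ over all convex combinations of $j$ matrices $C_i\in\Sym(m)$ with $\sigma(C_i)\leq(q-1)\pi+\beta$ is
\[
\min\{m\pi,\ j(q-1)\pi+\beta\}.
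\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:models}]
In both parts $1\leq q\leq n$. Write $n=aq+b$ with $0\leq b<q$, and set
\[
m_0=n-a=a(q-1)+b,\qquad \nu(m)=(n-m+1)(q-1).
\]
The function $\nu$ is non-increasing, and
\begin{equation}\label{eq:count}
\nu(m_0)=(a+1)(q-1)\geq m_0,\qquad \nu(m_0+1)=m_0-b.
\end{equation}

(1) The set $(\CP_q)_m$ consists of the matrices with at most $q-1$ negative eigenvalues. A convex combination of $n-m+1$ of them has at most $\min\{m,\nu(m)\}$ negative eigenvalues. This number is attained by averaging the negatives of suitable coordinate projections. By \eqref{eq:count}, its maximum over $1\leq m\leq n$ is $m_0$. So (i) holds if and only if $q'-1\geq m_0$.

(2) By \eqref{eq:Lm} and Lemma \ref{lem:phase}, condition (i) holds if and only if
\[
\frac{n\pi}2-\Theta'\geq\max_{1\leq m\leq n}\min\{m\pi,\ \nu(m)\pi+\beta\}.
\]
By \eqref{eq:count}, the minimum equals $m\pi$ for $m\leq m_0$, and $\nu(m)\pi+\beta$ for $m>m_0$. The right-hand side is therefore $\max\{m_0\pi,(m_0-b)\pi+\beta\}$. This is $m_0\pi+\beta$ if $b=0$, and $m_0\pi$ otherwise, which gives the formula for $\Theta^*$.

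Finally, by Lemma \ref{lem:phase} with $j=2$, the set $(\CL_\Theta)_{n-1}$ is convex if and only if
\[
\min\{(n-1)\pi,\ 2(q-1)\pi+\beta\}\leq(q-1)\pi+\beta.
\]
This means that $q=1$ or $n\pi/2-\Theta\geq(n-1)\pi$, that is, $|\Theta|\geq(n-2)\pi/2$. By Corollary \ref{cor:noloss}, and since $\Theta^*\leq\Theta$, these are exactly the phases with $\Theta^*=\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dirichlet}]
Apply Proposition \ref{prop:obstruction} with $M=\rr^n$ and $G=F$, and fix $u=\max_iu_i$, $r$ and $\ve$ as there. Suppose that $v\in C^2(B_r)\cap C(\overline B_r)$ satisfies $D^2v\in\partial F$ in $B_r$ and $|v-u|<\ve$ on $\partial B_r$.

No function $u_i-v$ has an interior maximum, since at such a point $D^2v\geq D^2u_i\in\Int F$. Hence $v\geq u-\ve$ in $B_r$. Thus $v$ satisfies \eqref{eq:sandwich}, which is impossible. The rescaling $v\mapsto r^{-2}v(r\,\cdot)$ preserves the equation, so we can take
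\[
\mathcal U=\{\phi\in C(\partial B):\ |\phi-r^{-2}u(r\,\cdot)|<\ve r^{-2}\text{ on }\partial B\}.
\]
We saw in the previous proof that $(\CL_\Theta)_{n-1}$ is not convex when $\Theta$ is subcritical.
\end{proof}

\appendix

\section{The phase of a convex combination}\label{app}

A homogeneous real polynomial $P$ is {\it hyperbolic} in the direction $e$ if $P(e)\neq0$ and, for every $X$, all roots of $t\mapsto P(X+te)$ are real. We use the solution of the Lax conjecture, which A.S. Lewis, P.A. Parrilo and M.V. Ramana, \cite{LPR}, derived from a theorem of J.W. Helton and V. Vinnikov, \cite{HV}:
\begin{quote}
if $p$ is a polynomial of degree $m$ on $\rr^3$, hyperbolic in the direction $(1,0,0)$ and with $p(1,0,0)=1$, then $p(t,a,b)=\det(tI+aS+bS')$ for some $S,S'\in\Sym(m)$.
\end{quote}
Inequality \eqref{eq:weyl} below is an instance of the Weyl inequalities for hyperbolic polynomials; see \cite{Se}.

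\begin{proof}[Proof of Lemma \ref{lem:phase}]
The upper bound $m\pi$ is trivial. For the other upper bound we may assume $\beta<\pi$. Indeed, the case $\beta=\pi$ follows by replacing $C_i$ with $C_i+\ve I$ and letting $\ve\to0$.

On $\Sym(m)\times\rr$ consider the homogeneous polynomial of degree $m$
\[
P(C,\tau)=\operatorname{Im}\big(e^{-i\beta}\det(C+i\tau I)\big),
\]
and let $e=(I,0)$. Then $P(e)=-\sin\beta\neq0$. Since $\arg(\lambda+i)=\arccot\lambda$, the number $P(C+tI,1)$ vanishes exactly when $\sigma(C+tI)\in\beta+\pi\mathbb Z$. As $t$ runs over $\rr$, the function $\sigma(C+tI)$ decreases strictly from $m\pi$ to $0$. So there are $m$ real roots, and the number of positive ones is
\[
N(C)=\#\{l\in\{0,\dots,m-1\}:\ l\pi+\beta<\sigma(C)\}.
\]
By homogeneity the roots are real for all $\tau\neq0$, and they are clearly real for $\tau=0$. Thus $P$ is hyperbolic in the direction $e$.

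Given $C,C'\in\Sym(m)$, apply the quoted theorem to
\[
p(t,a,b)=P\big(te+a(C,1)+b(C',1)\big)/P(e).
\]
If $a,b\geq0$ and $a+b=1$, then $N(aC+bC')$ is the number of negative eigenvalues of $aS+bS'$. It follows that
\begin{equation}\label{eq:weyl}
N(aC+bC')\leq N(C)+N(C').
\end{equation}
For an integer $l\geq0$, the inequality $\sigma(C)\leq l\pi+\beta$ is equivalent to $N(C)\leq l$. By \eqref{eq:weyl} and induction, a convex combination of $C_1,\dots,C_j$ has $N\leq j(q-1)$, hence $\sigma\leq j(q-1)\pi+\beta$.

To see that the bound is sharp, we average diagonal matrices with equal weights and let a parameter $t$ tend to $+\infty$.

If $j(q-1)\geq m$, cover $\{1,\dots,m\}$ by sets $J_1,\dots,J_j$ with at most $q-1$ elements each. Let $C_i$ have entries $-t^2$ on $J_i$ and $t$ elsewhere. Then $\sigma(C_i)\to|J_i|\pi\leq(q-1)\pi$. All diagonal entries of the average tend to $-\infty$, so its $\sigma$ tends to $m\pi$.

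If $j(q-1)<m$, take disjoint sets $J_i\subset\{1,\dots,m-1\}$ with $q-1$ elements each, and fix $0<\beta'<\beta$. Let $C_i$ have entries $-t^2$ on $J_i$, $\cot\beta'$ in the last position, and $t$ elsewhere. Then $\sigma(C_i)\to(q-1)\pi+\beta'$, while $\sigma$ of the average tends to $j(q-1)\pi+\beta'$. Letting $\beta'\to\beta$ completes the proof.
\end{proof}

\begin{thebibliography}{HLP}

\bibitem[AF]{AF} A. Andreotti, T. Frankel, {\it The Lefschetz theorem on hyperplane sections}. Ann. of Math. (2) {\bf 69} (1959), 713--717.

\bibitem[Bu]{Bu} L. Bungart, {\it Piecewise smooth approximations to $q$-plurisubharmonic functions}. Pacific J. Math. {\bf 142} (1990), 227--244.

\bibitem[CIL]{CIL} M.G. Crandall, H. Ishii, P.-L. Lions, {\it User's guide to viscosity solutions of second order partial differential equations}. Bull. Amer. Math. Soc. {\bf 27} (1992), 1--67.

\bibitem[DF]{DF} K. Diederich, J.E. Forn\ae ss, {\it Smoothing $q$-convex functions and vanishing theorems}. Invent. Math. {\bf 82} (1985), 291--305.

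\bibitem[GW]{GW} R.E. Greene, H. Wu, {\it $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}. Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 12} (1979), 47--84.

\bibitem[HL1]{HL1} F.R. Harvey, H.B. Lawson, {\it Dirichlet duality and the nonlinear Dirichlet problem}. Comm. Pure Appl. Math. {\bf 62} (2009), 396--443.

\bibitem[HL2]{HL2} F.R. Harvey, H.B. Lawson, {\it Dirichlet duality and the nonlinear Dirichlet problem on Riemannian manifolds}. J. Differential Geom. {\bf 88} (2011), 395--482.

\bibitem[HLP]{HLP} F.R. Harvey, H.B. Lawson, S. Pli\'s, {\it The Richberg technique for subsolutions}. arXiv:2005.04033.

\bibitem[HV]{HV} J.W. Helton, V. Vinnikov, {\it Linear matrix inequality representation of sets}. Comm. Pure Appl. Math. {\bf 60} (2007), 654--674.

\bibitem[Is]{Is} H. Ishii, {\it Perron's method for Hamilton--Jacobi equations}. Duke Math. J. {\bf 55} (1987), 369--384.

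\bibitem[Kr]{Kr} N.V. Krylov, {\it On the existence of smooth solutions for fully nonlinear elliptic equations with measurable ``coefficients'' without convexity assumptions}. Methods Appl. Anal. {\bf 19} (2012), 119--146.

\bibitem[LPR]{LPR} A.S. Lewis, P.A. Parrilo, M.V. Ramana, {\it The Lax conjecture is true}. Proc. Amer. Math. Soc. {\bf 133} (2005), 2495--2499.

\bibitem[Mi]{Mi} J. Milnor, {\it Morse theory}. Annals of Mathematics Studies 51, Princeton University Press, 1963.

\bibitem[MS]{MS} C. Mooney, O. Savin, {\it Non $C^1$ solutions to the special Lagrangian equation}. Duke Math. J. {\bf 173} (2024).

\bibitem[NV]{NV} N. Nadirashvili, S. Vl\u{a}du\c{t}, {\it Singular solution to special Lagrangian equations}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 27} (2010), 1179--1188.

\bibitem[Ri]{Ri} R. Richberg, {\it Stetige streng pseudokonvexe Funktionen}. Math. Ann. {\bf 175} (1968), 257--286.

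\bibitem[Se]{Se} D. Serre, {\it Weyl and Lidski\u{\i} inequalities for general hyperbolic polynomials}. Chinese Ann. Math. Ser. B {\bf 30} (2009), 785--802.

\bibitem[WY]{WY} D. Wang, Y. Yuan, {\it Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems}. Amer. J. Math. {\bf 135} (2013), 1157--1177.

\bibitem[Yu]{Yu} Y. Yuan, {\it Global solutions to special Lagrangian equations}. Proc. Amer. Math. Soc. {\bf 134} (2006), 1355--1358.

\end{thebibliography}

\end{document}
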